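\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\tfrac12}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\numberwithin{equation}{section}

\begin{document}
\title{Extreme values for $S_n(\sigma,t)$ in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11M06, 11M26, 11M41}
\keywords{Selberg class, argument, omega results, resonance method}

\begin{abstract}
Let $\pi S_0(\sigma,t)$ be the argument of an $L$-function at $\sigma+it$, and let $S_n(\sigma,t)$ be the $n$-th antiderivative of $S_0(\sigma,t)$. We ask which of the known omega results for these functions hold with no hypothesis on the zeros. For every $n\geq1$ they do, in any degree. In particular, the bounds of Bondarenko--Seip and Chirre hold unconditionally for every Dedekind zeta function. For $n=0$ they do not. Using the recently announced zero-free half-plane for $\zeta(s)$, we construct an element of the Selberg class whose coefficients at the primes are $1+O(p^{-1/800})$ and whose argument on the critical line is bounded. More generally, every order $(\log t)^{\alpha}$ with $0\leq\alpha\leq1$ occurs.
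\end{abstract}

\maketitle

\section{Introduction}

Extreme values of the argument of an $L$-function are usually found by making a sum over primes large. One then has to show that zeros off the critical line do not cancel this sum, and for this one uses the Riemann hypothesis (RH) or a strong zero-density theorem. We show that for the antiderivatives of the argument no such information is needed, and that for the argument itself the cancellation can be complete.

\subsection{Background} The Selberg class $\mathcal S$ \cite{Se2} consists of the Dirichlet series $F(s)=\sum a(m)m^{-s}$ with the following properties.
\begin{enumerate}[(i)]
\item $a(m)\ll_\varepsilon m^{\varepsilon}$ for every $\varepsilon>0$.
\item $(s-1)^rF(s)$ is entire of finite order for some integer $r\geq0$, which we take minimal.
\item There is a factor $\gamma(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)$, with $Q,\lambda_j>0$ and $\re\mu_j\geq0$, such that $\gamma(s)F(s)=\omega\,\overline{\gamma(1-\bar s)F(1-\bar s)}$ with $|\omega|=1$.
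\item $\log F(s)=\sum b(m)m^{-s}$, where $b$ is supported on prime powers and $b(m)\ll m^{\theta}$ for some $0\leq\theta<\hh$.
\end{enumerate}
For $\sigma\geq\hh$ put $S(\sigma,t)=S_0(\sigma,t)=\frac1\pi\arg F(\sigma+it)$, the argument being continued horizontally from $+\infty$. If this path meets a zero or the pole, we take the mean of the two one-sided limits in $t$. For $n\geq1$ put
$$
S_n(\sigma,t)=\int_0^tS_{n-1}(\sigma,u)\d u+\delta_{n,\sigma}.
$$
Here $\delta_{1,\sigma}=\frac1\pi\int_\sigma^\infty\log|F(x)|\d x$, and the constants $\delta_{n,\sigma}$ with $n\geq2$ may be chosen freely. We omit $\sigma$ when it equals $\hh$. Thus $S(t)$ is the fluctuating term in the formula counting the zeros of $F$ up to height $t$. We write $\log_j$ for the $j$-fold iterated logarithm.

\subsection{Behavior under the Riemann hypothesis} For $F=\zeta$, Montgomery \cite{M} deduced from RH that $S(t)=\Omega_\pm((\log t/\log_2t)^{1/2})$. The best known order is the one below. It is due to Bondarenko and Seip for $\sigma=\hh$ and $n\leq1$, and to Chirre in general.

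\begin{theorem}[cf. Bondarenko and Seip \cite{BS}, Chirre \cite{C}]\label{known}
Let $F=\zeta$ and assume RH. Fix $0\leq\beta<1$ and $n\geq0$. For large $T$ and $\hh\leq\sigma\leq\hh+1/\log_2T$,
$$
\max_{T^\beta\leq t\leq T}|S_n(\sigma,t)|\gg\frac{(\log T\log_3T)^{1/2}}{(\log_2T)^{n+1/2}}.
$$
For $n\equiv1 \pmod 4$ the absolute value can be dropped.
\end{theorem}

On the critical line both signs are now known for all $n$, still under RH, by work of Chirre and Mahatab \cite{CM1,CM2} and Zhao \cite{Z}.

\subsection{Behavior without the Riemann hypothesis} Selberg \cite{Se1} gave the first unconditional results for $\zeta$. Tsang \cite{T1,T2} sharpened them to
$$
S(t)=\Omega_\pm\bigg(\frac{(\log t)^{1/3}}{(\log_2t)^{1/3}}\bigg)\qquad\text{and}\qquad S_1(t)=\Omega_+\bigg(\frac{(\log t)^{1/2}}{(\log_2t)^{3/2}}\bigg).
$$
This line of work relies on Selberg's density theorem. Density theorems of that strength are out of reach for general $L$-functions of degree at least three; see the discussion in \cite{Sou}. Our first two results use none.

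\begin{theorem}\label{pos}
Let $F\in\mathcal S$ satisfy
\begin{equation}\label{hypP}
b(m)\geq0\ \text{ for all }m,\qquad\sum_{x<p\leq ex}b(p)\gg\frac{x}{\log x}\ \text{ for large }x.
\end{equation}
Fix $0\leq\beta<1$. There are constants $c_n>0$ such that, for large $T$ and $\hh\leq\sigma\leq\hh+1/\log_2T$,
$$
\max_{T^\beta\leq t\leq T}S_1(\sigma,t)\geq c_1\frac{(\log T\log_3T)^{1/2}}{(\log_2T)^{3/2}},\qquad
\max_{T^\beta\leq t\leq T}|S_n(\sigma,t)|\geq c_n\frac{(\log T\log_3T)^{1/2}}{(\log_2T)^{n+1/2}}\quad(n\geq2).
$$
\end{theorem}

Without positivity we reach Tsang's order for $S_1$, even in very short intervals.

\begin{theorem}\label{gen}
Let $F\in\mathcal S$ satisfy, for some $\kappa_F>0$,
\begin{equation}\label{hypM}
\sum_{p\leq x}\frac{|b(p)|^2}{p}=\kappa_F\log_2x+O(1).
\end{equation}
There are constants $c_n>0$ such that, for large $T$, $\log T\leq H\leq T$ and $\hh\leq\sigma\leq\hh+1/\log_2H$,
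$$
\max_{T\leq t\leq T+H}S_1(\sigma,t)\geq c_1\frac{(\log H)^{1/2}}{(\log_2H)^{3/2}},\qquad
\max_{T\leq t\leq T+H}|S_n(\sigma,t)|\geq c_n\frac{(\log H)^{1/2}}{(\log_2H)^{n+1/2}}\quad(n\geq2).
$$
\end{theorem}

Of the axioms, these two proofs use only (iv) and the fact that $(s-1)^rF(s)$ is entire with polynomial growth in vertical strips. Both properties are known for unitary cuspidal representations of $\mathrm{GL}(d)$ over $\mathbb Q$ with $d\geq2$ \cite{RS}. For these, \eqref{hypM} follows from Hypothesis H of Rudnick and Sarnak \cite{LWY}, which is classical for $d\leq4$ and was established for all $d$ by Jiang \cite{J}. Dedekind zeta functions satisfy \eqref{hypP} by the prime ideal theorem.

\begin{corollary} The following hold unconditionally.
\begin{enumerate}
\item For the Dedekind zeta function of any number field,
$$S_1(t)=\Omega_+\bigg(\frac{(\log t\log_3t)^{1/2}}{(\log_2t)^{3/2}}\bigg).$$
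\item For any cuspidal automorphic $L$-function over $\mathbb Q$ of degree $d\geq 2$,
$$S_1(t)=\Omega_+\bigg(\frac{(\log t)^{1/2}}{(\log_2t)^{3/2}}\bigg).$$
\end{enumerate}
\end{corollary}

Theorems \ref{pos} and \ref{gen} leave out $n=0$ and the negative values of $S_1$. Our main result shows that both omissions are necessary, even for a function whose Euler product is a small perturbation of that of $\zeta$. It uses one recent input, from the preprint \cite{O}:
\begin{equation}\label{QRH}
\zeta(s)\neq0\quad\text{for }\re s>\tfrac78 .
\end{equation}
After a change of numerical constants, any zero-free half-plane $\re s>\Theta$ with $\Theta<1$ would serve.

\begin{theorem}\label{twin}
Let $0\leq\alpha\leq1$. There exists $F\in\mathcal S$, with real coefficients and a simple pole at $s=1$, such that
\begin{equation}\label{close}
\Big|b(m)-\frac{\Lambda(m)}{\log m}\Big|\leq\frac{\Lambda(m)}{\log m}\,m^{-1/800}\qquad(m\geq2),
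\end{equation}
and such that the following hold as $t\to\infty$, uniformly for $\hh\leq\sigma\leq\frac34$.
\begin{enumerate}
\item $S(\sigma,t)=O((\log t)^\alpha)$. If $\alpha>0$, then also $S(\sigma,t)=\Omega_\pm((\log t)^\alpha)$.
\item $S_1(\sigma,t)\geq\log t$.
\end{enumerate}
\end{theorem}

By \eqref{close}, these functions satisfy \eqref{hypP} and \eqref{hypM}. For $\alpha=0$ the function $S(t)$ is bounded. Hence neither Selberg's omega theorem nor his central limit theorem for $S(t)$ extends to his class. For $\alpha=1$ we see that von Mangoldt's bound $S(t)=O(\log t)$ cannot be improved in $\mathcal S$. The functions constructed violate the analogue of RH: they have only finitely many zeros on the critical line.

We do not improve the order in Theorem \ref{known} for $\zeta$, which is still below the prediction of \cite{FGH}. Nor do we decide whether $S(t)$ is unbounded for every automorphic $L$-function. Theorem \ref{twin} shows that this cannot be deduced from (i)--(iv) and \eqref{hypM}.

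\subsection{Strategy outline} There are three steps.

\subsubsection{Step 1: A convolution formula with positive terms} The convolution formulas of Selberg and Tsang contain a sum over zeros that has no fixed sign. We convolve $S_1$ with the kernel of Lindel\"of's summation formula. Then every zero contributes a nonnegative amount. The sum over primes no longer converges, but it continues analytically as the logarithm of a product $G$ of horizontal shifts of $F$.

\subsubsection{Step 2: The resonators} The function $G$ is holomorphic off the real axis, so its large values can be found without knowing its zeros. We use versions of the resonators of Bondarenko and Seip \cite{BS1,BS} and of Soundararajan \cite{So}. The latter was applied to the Selberg class in \cite{AP}.

\subsubsection{Step 3: The construction} We write down a function that satisfies a functional equation by symmetry and has zeros along a curve near $\re s=0.995$. A reflection in this line makes the primes move the zeros horizontally and not vertically. A fixed point argument then turns the function into an Euler product. Creating zeros by perturbing the primes is familiar for Beurling systems \cite{DMV}. Dobner \cite{D} argued heuristically that zeros off the line may obstruct omega results for $S(t)$.

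\smallskip

Throughout, $s=\sigma+it$ and $\tau=|t|+3$. In Sections 2--4, implied constants may depend on $F$ and $\beta$.

\section{Some results for $S_n(\sigma,t)$}

\subsection{Bounds for $S_1(\sigma,t)$} We begin with some standard facts.

\begin{lemma}\label{basic}
For $\sigma\geq\hh$ and $t\in\R$,
\begin{equation}\label{Lit}
\pi S_1(\sigma,t)=\int_\sigma^\infty\log|F(x+it)|\d x\leq C\log\tau .
\end{equation}
Moreover, the rectangle $[\hh,2]\times[t-1,t+1]$ contains $O(\log\tau)$ zeros of $F$, and the integral of $\big|\log|F|\big|$ over it is $O(\log\tau)$.
\end{lemma}

\begin{proof}
The identity is the real part of Littlewood's lemma, as in \cite[\S9.9]{Ti}. The inequality follows from polynomial growth. For the other assertions, apply Jensen's formula and the sub-mean value inequality to $\log|(z-1)^rF(z)|$ on the disc $|z-2-it|\leq2$. At its centre this function is bounded below.
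\end{proof}

\subsection{Convolution formula} For $J\geq1$ define
$$
G(s)=\prod_{j=0}^\infty F\Big(s+\frac{j+\frac12}{J}\Big),\qquad K(u)=\frac{\pi J}{2\cosh^2(\pi Ju)} .
$$
Then $\int K=1$, and $G$ is meromorphic with real poles only. For $\sigma\geq2$,
\begin{equation}\label{G}
G(s)=\sum_{m\geq1}\frac{g(m)}{m^s}=\exp\bigg(\sum_{m\geq2}\frac{b(m)w(m)}{m^s}\bigg),\qquad w(m)=\frac1{2\sinh(\frac{\log m}{2J})}\leq\frac{J}{\log m}.
\end{equation}
At most $2J$ of the shifts of a point with $\sigma\geq\hh$ have real part less than $2$. Therefore
\begin{equation}\label{Gbound}
\sum_m|g(m)|m^{-2}\leq e^{CJ},\qquad |G(s)|\leq\tau^{CJ}\quad(\sigma\geq\hh,\ |t|\geq1).
\end{equation}
Finally, put $\Psi(x+iy)=0$ for $x<0$, and for $x\geq0$ put
$$
\Psi(x+iy)=\log\frac{\cosh\pi y}{|\cos\pi(x+iy)|}=-\frac12\log\Big(1-\frac{\sin^2\pi x}{\cosh^2\pi y}\Big)\geq0 .
$$

\begin{proposition}\label{conv}
Let $\sigma\geq\hh$, and suppose that $t\neq0$ is not the ordinate of a zero of $F$. Then
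$$
\pi J\int_{-\infty}^\infty S_1(\sigma,t+u)K(u)\d u=\log|G(s)|+\sum_\rho\Psi\big(J(\rho-s)\big)-r\,\Psi\big(J(1-s)\big),
$$
where $\rho$ runs over the zeros of $F$ with multiplicity.
\end{proposition}

\begin{proof}
Both $\Psi$ and its gradient vanish on $x=0$. Hence, as distributions,
$$
\frac1{2\pi}\Delta\Psi=\frac{\pi}{2\cosh^2\pi y}\,\mathbf 1_{x>0}-\sum_{j\geq0}\delta_{j+1/2}.
$$
The function $L(z)=\log|F(s+z/J)|$ satisfies $\frac1{2\pi}\Delta L=\sum_\rho\delta_{J(\rho-s)}-r\delta_{J(1-s)}$. Its singularities are off the real axis, so they avoid the logarithmic singularities of $\Psi$.

We claim that $\int L\,\Delta\Psi=\int\Psi\,\Delta L$. This is Green's identity if $\Psi$ is first multiplied by a smooth cutoff to $|x|,|y|\leq R$. We may let $R\to\infty$ by Lemma \ref{basic}, because $\Psi$ and $\nabla\Psi$ are $O(e^{-2\pi|y|})$ for $|y|\geq1$, and $L\ll2^{-x/J}$ for large $x$. It remains to note that $\int_0^\infty L(x+iy)\d x=\pi JS_1(\sigma,t+y/J)$ by \eqref{Lit}, and that $\sum_jL(j+\hh)=\log|G(s)|$.
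\end{proof}

We now pass to a convergent series. Given $\sigma\geq\hh$ and $\lambda\geq1$, let
$$
D(t)=\sum_{m\geq1}d(m)m^{-it},\qquad d(m)=\frac{g(m)}{m^{\sigma}}\exp\Big(-\frac{(\log m)^2}{4\lambda}\Big).
$$
Since $\frac32\xi-\xi^2/(4\lambda)\leq\frac94\lambda$ for real $\xi$, we get from \eqref{Gbound} that
\begin{equation}\label{Dbound}
\sum_m|d(m)|\leq e^{9\lambda/4+CJ}.
\end{equation}

\begin{proposition}\label{transfer}
Let $T$ and $V$ be large, $1\leq J\leq\log_2T$, $\lambda\geq1$ and $U=\frac1{10}\log T$. Suppose that $|D(t)|\geq e^V$ for some $t$ with $4U\leq t\leq2T$. Then
$$
\max_{|u|\leq3U}S_1(\sigma,t+u)\geq\frac{V}{2\pi J},\qquad\max_{|u|\leq3U}|S_n(\sigma,t+u)|\gg_n\frac{V}{J^n}\quad(n\geq2).
$$
\end{proposition}

\begin{proof}
Termwise integration gives
$$
D(t)=\frac1i\sqrt{\frac\lambda\pi}\int_{\re z=3/2}G(s+z)e^{\lambda z^2}\d z .
$$
Move the part $|\im z|\leq U$ of the contour to $\re z=0$. No pole is crossed. By \eqref{Gbound}, the rest of the new contour contributes $O\big(T^{O(J)}\sqrt\lambda\,e^{\lambda(9/4-U^2)}\big)=o(1)$. Hence $\log|G(\sigma+it_1)|\geq V-1$ for some $t_1$ with $|t_1-t|\leq U$. By continuity we may assume that $t_1$ is not an ordinate.

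Apply Proposition \ref{conv} at $t_1$ and discard the sum over zeros. The pole contributes $O(1)$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and put $K_1(u)=K(u)\chi(u/U)$. The upper bound in \eqref{Lit} and the decay of $K$ allow us to replace $K$ by $K_1$, and so
$$
\pi J\int S_1(\sigma,t_1+u)K_1(u)\d u\geq V-O(1)\geq\frac V2 .
$$
Since $K_1\geq0$ and $\int K_1\leq1$, the first claim follows. For the second, integrate by parts $n-1$ times and use $\|K_1^{(n-1)}\|_1\ll_nJ^{n-1}$.
\end{proof}

\section{The resonators}

\subsection{Nonnegative coefficients} The first resonator is a continuous form of the one in \cite{BS1,BS}.

\begin{lemma}\label{long}
Assume \eqref{hypP} and fix $0<\beta<1$. Let $T$ be large, $N=T^{(1-\beta)/10}$, $\lambda=\log N$, $J=\log_2T$ and $\hh\leq\sigma\leq\hh+1/J$. Then
$$
\max_{2T^\beta\leq t\leq T/2}\log|D(t)|\gg\Big(\frac{\log T\log_3T}{\log_2T}\Big)^{1/2}.
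$$
\end{lemma}

\begin{proof}
Let $y=\log T\log_2T$. For integers $1\leq k\leq J$, let $P_k$ be the set of primes in $(e^ky,e^{k+1}y]$. These primes are at most $(\log T)^3$, and $|P_k|\ll e^k\log T$. With a small constant $a>0$, define a completely multiplicative function $f$ by
$$
f(p)=\frac{a}{k\,e^{k/2}(\log_3T)^{1/2}}\quad(p\in P_k),
$$
and $f(p)=0$ at all other primes. For $p\in P_k$ we have $\log f(p)^{-2}\leq3k+O_a(\log_4T)$. Therefore, for large $T$,
$$
Z:=\sum_mf(m)^2=T^{o(1)}\leq N,\qquad\sum_k\sum_{p\in P_k}\frac{f(p)^2}{1-f(p)^2}\log f(p)^{-2}\ll a^2\log T .
$$
Let $\mathbf m$ be a random integer with $\mathbb P(\mathbf m=m)=f(m)^2/Z$. The last sum is the expectation of $\log f(\mathbf m)^{-2}$, and we fix $a$ so that it is at most $\frac14\log N$. Put
$$
\mathcal M=\{m:f(m)^2\geq N^{-1}\},\qquad\mathcal M_0=\{m:f(m)^2\geq N^{-1/2}\}.
$$
Then $|\mathcal M|\leq N^2$ and $\mathcal M_0\cdot\mathcal M_0\subset\mathcal M$. Markov's inequality gives $\mathbb P(\mathbf m\in\mathcal M_0)\geq\hh$. Define
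$$
\psi(\xi)=\Big(\frac T2\,\mathbb P\big(\mathbf m\in\mathcal M,\ |\xi-\log\mathbf m|\leq1/T\big)\Big)^{1/2},\qquad R(t)=\int\psi(\xi)e^{-it\xi}\d\xi .
$$
We have $\int\psi^2\leq1$. Thus $\int|R|^2\leq2\pi$ by Plancherel's theorem, and $|R(t)|^2\leq2N^2/T$ by the Cauchy--Schwarz inequality. Moreover,
$$
A(v):=\frac1{2\pi}\int|R(t)|^2e^{-itv}\d t=\int\psi(\xi)\psi(\xi+v)\d\xi\geq0 .
$$
Let $l\in\mathcal M_0$ and $|h|\leq1/T$. Since $\mathbb P(\mathbf m=lm)=f(l)^2\,\mathbb P(\mathbf m=m)$,
$$
\psi(\xi)\psi(\xi+\log l+h)\geq\frac T2f(l)\,\mathbb P\big(\mathbf m\in\mathcal M_0,\ |\xi-\log\mathbf m|\leq1/T,\ |\xi+h-\log\mathbf m|\leq1/T\big).
$$
Integrating in $\xi$ gives $A(\log l+h)\geq f(l)/4$. The function $\Phi(t)=\max(1-2|t|/T,0)$ is the Fourier transform of a probability measure that gives mass $\gg1$ to $[-1/T,1/T]$. All $d(l)$ are nonnegative, so
\begin{equation}\label{res}
\int D(t)|R(t)|^2\Phi(t)\d t\gg\sum_{l\in\mathcal M_0}d(l)f(l).
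\end{equation}

For $p\in P_k$ we have $w(p)\gg1$ and $p^{-\sigma}\gg p^{-1/2}$. By \eqref{hypP}, for suitable constants $c',c>0$,
$$
\sum_p\frac{b(p)w(p)f(p)}{p^\sigma}\geq c'\sum_{k\leq J}\frac{y^{1/2}}{k\log_2T\,(\log_3T)^{1/2}}\geq V:=c\Big(\frac{\log T\log_3T}{\log_2T}\Big)^{1/2}.
$$
Choose numbers $0\leq x_p\leq b(p)w(p)f(p)p^{-\sigma}$ whose sum is $V$. Let $l=\prod p^{\nu_p}$ satisfy $f(l)\neq0$ and $\sum\nu_p\leq2V$. By \eqref{G} we have $g(l)f(l)l^{-\sigma}\geq\prod x_p^{\nu_p}/\nu_p!$. Both $\log l$ and $\log f(l)^{-2}$ are $O(VJ)$, so $l\in\mathcal M_0$ and $(\log l)^2/\lambda=o(V)$. Hence the sum in \eqref{res} is at least
$$
e^{-o(V)}\sum_{j\leq2V}\frac{V^j}{j!}=e^{V-o(V)}.
$$
By \eqref{Dbound}, the range $|t|\leq2T^\beta$ contributes $O(T^{\beta-1}N^5)=o(1)$ to the integral in \eqref{res}. Since $|D|$ is even and $\int|R|^2\leq2\pi$, the lemma follows.
\end{proof}

\subsection{General coefficients} Here we follow \cite{So}.

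\begin{lemma}\label{short}
Assume \eqref{hypM}. Let $H$ be large, $\lambda=\frac1{10}\log H$, $J=\log_2H$ and $\hh\leq\sigma\leq\hh+1/J$. Then, for every real $T$,
$$
\max_{2H/5\leq t-T\leq3H/5}\log|D(t)|\gg\Big(\frac{\log H}{\log_2H}\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $y=(\log H)^{1/(1-2\theta)}$, and let $P$ be the set of primes in $(y,y^B]$. By \eqref{hypM} we can fix $B$ so that $\sum_{p\in P}|b(p)|^2/p\asymp1$. Put $N=H^{1/4}$ and $V=a(\log H/\log_2H)^{1/2}$, with a small constant $a>0$. Let $f$ be the multiplicative function supported on square-free products of primes of $P$ with $f(p)=Vb(p)p^{-1/2}$. By (iv), $|f(p)|\leq1$. Since $\log p\asymp J$ on $P$,
$$
x_p:=g(p)\overline{f(p)}p^{-\sigma}\asymp V|b(p)|^2/p,\qquad0\leq x_p\leq1 .
$$

Let $R(t)=\sum_{m\leq N}f(m)m^{-it}$ and $Z=\prod_p(1+|f(p)|^2)$. Fix a smooth probability density $\Phi$ supported in $[\frac25,\frac35]$, and let $\langle\cdot\rangle$ denote the mean against $H^{-1}\Phi((t-T)/H)$. If $m'\leq N$ and $k\neq m'$ are positive integers, then $|\log(k/m')|\geq1/(2N)$, and so $\langle(m'/k)^{it}\rangle\ll H^{-3/2}$. Together with \eqref{Dbound}, this gives $\langle|R|^2\rangle\leq2Z$ and
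$$
\langle D|R|^2\rangle=\sum_{lm\leq N,\ (l,m)=1}d(l)\overline{f(l)}\,|f(m)|^2+o(Z).
$$
Form random coprime integers $\mathbf l$ and $\mathbf m$ as follows. Independently for each $p\in P$, assign $p$ to $\mathbf l$, to $\mathbf m$ or to neither, with odds $x_p:|f(p)|^2:1$. The last sum equals
$$
\prod_{p\in P}\big(1+|f(p)|^2+x_p\big)\cdot\mathbb E\Big[\mathbf 1_{\mathbf{lm}\leq N}\,e^{-(\log\mathbf l)^2/(4\lambda)}\Big].
$$
We have $\mathbb E\log\mathbf m\ll V^2J=a^2\log H$ and $\mathbb E\log\mathbf l\ll VJ$. For small $a$, Markov's inequality shows that with probability at least $\hh$ we have both $\mathbf{lm}\leq N$ and $\log\mathbf l\ll VJ$. The expectation is thus at least $e^{-O(J)}$. The product is at least $Z\prod(1+x_p/2)\geq Ze^{cV}$ for some $c>0$. Dividing by $\langle|R|^2\rangle$ proves the lemma.
\end{proof}

\section{Proof of Theorems \ref{pos} and \ref{gen}}

In Theorem \ref{pos} we may assume that $\beta>0$. Apply Proposition \ref{transfer} with $J=\log_2T$ at the point $t$ given by Lemma \ref{long}. For large $T$ the interval $[t-3U,t+3U]$ lies in $[T^\beta,T]$, and the theorem follows.

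For Theorem \ref{gen}, use Lemma \ref{short} and $J=\log_2H$. Since $3U\leq\frac3{10}H$, the interval $[t-3U,t+3U]$ lies in $[T,T+H]$. \qed

\section{Proof of Theorem \ref{twin}}

The notation of the previous three sections is no longer in force. We set
$$
\eta=\tfrac1{400},\qquad A=4/\eta=1600,\qquad\sigma_0=1-2\eta,\qquad h=2\sigma_0-1,\qquad z=s-\hh .
$$
Let $Q$ be a large constant and $\varepsilon=Q^{-\eta}$. Until $Q$ is fixed at the end of \S\ref{euler}, all implied constants are absolute. We call a function \emph{real} if $v(\bar s)=\overline{v(s)}$.

\subsection{Auxiliary functions} By \eqref{QRH}, the functions
$$
\ell_0(s)=\log\Big(\frac{s-1}{s+2}\,\zeta(s)\Big),\qquad Z(s)=-\frac{\zeta'}{\zeta}(s)-\frac1{s-1}=-\ell_0'(s)-\frac1{s+2}
$$
are holomorphic and real in $\sigma>\frac78$. They are bounded in $\sigma\geq1.001$, and the Borel--Carath\'eodory theorem gives $\ell_0\ll\log\tau$ in $\sigma\geq0.88$. Apply the three lines theorem to $w\mapsto\ell_0(w)e^{(w-it)^2}$ between these two abscissae, and then use Cauchy's estimate. Since $(1.001-0.975)/(1.001-0.88)<\frac14$, we obtain
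\begin{equation}\label{tame}
\ell_0(s),\ Z(s)\ll(\log\tau)^{1/4}\qquad(\sigma\geq1-8\eta).
\end{equation}
This is our only use of \eqref{QRH}.

Let $2c=A(\sigma_0+\hh)+1$ and $\gamma(s)=Q^s\,\Gamma(s)\Gamma(s+1)^{A-1}$. For $|\re z|\leq1$ define
$$
X(s)=Q^{s-\sigma_0}(s+2)\,\Gamma(s+1)^A\,\frac{\cos^{2A}(\pi z/4)}{(4-z^2)^{c}},\qquad P(s)=\tfrac15\big(\log(4-z^2)\big)^\alpha\cosh z .
$$
In this strip $\re(4-z^2)\geq3$. So $X$ and $P$ are holomorphic and real there, and $X$ has no zeros. We have $P(s)=P(1-s)$, and the function
\begin{equation}\label{sym}
\frac{s+2}{s-1}\,\frac{\gamma(s)}{X(s)}=\frac{Q^{\sigma_0}(4-z^2)^c}{s(s-1)\cos^{2A}(\pi z/4)}
\end{equation}
is also invariant under $s\mapsto1-s$. Stirling's formula gives
\begin{equation}\label{X}
|X(s)|\asymp(Q\tau^A)^{\sigma-\sigma_0},\qquad\text{and}\qquad\frac{X'}{X}(s)=\log(Qt^A)+O(1/t)\ \text{ for }t\geq1 .
\end{equation}
For $-3\eta<\sigma<1+3\eta$, both $|P|$ and $|P'|$ are at most $0.46\log\tau+O(1)$.

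We shall use the Wiener--Hopf splitting in the following form.

\begin{lemma}\label{split}
Let $v$ be holomorphic, real and $O(\varepsilon\tau^{-3})$ in a strip $a_1<\sigma<a_2$ of width at least $2\eta$. Then $v=v^-+v^+$, where $v^-$ is holomorphic and real in $\sigma<a_2$, and $v^+$ is holomorphic and real in $\sigma>a_1$. Moreover,
$$
v^-(s)\ll\varepsilon/\tau\quad(\sigma\leq a_2-\eta),\qquad v^+(s)\ll\varepsilon/\tau\quad(\sigma\geq a_1+\eta).
$$
\end{lemma}

\begin{proof}
Put $v^\pm(s)=\pm\frac1{2\pi i}\int\frac{v(w)}{s-w}\d w$. The integral is taken upwards along a vertical line of the strip, lying to the left of $s$ for $v^+$ and to the right of $s$ for $v^-$. Cauchy's formula gives the decomposition. For the bounds, take the line at distance $\eta/2$ from the edge of the strip.
\end{proof}

\subsection{A fixed point} Let $\mathcal K$ be the set of pairs $(\ell,k)$ of real holomorphic functions, with $\ell$ defined in $\sigma>1-7\eta$ and $k$ defined in $\sigma<1+2\eta$, such that
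$$
|\ell(s)-\ell_0(s)|\leq(\log\tau)^{1/4},\qquad|k(s)|\leq1/\tau .
$$
This set is nonempty and convex. By Montel's theorem it is compact for locally uniform convergence. We now define a map from $\mathcal K$ to itself. Given $(\ell,k)\in\mathcal K$, put
\begin{align*}
B(s)&=\exp\big(P(s)-\ell(s+h)-\ell(1-s+h)\big)&&(-3\eta<\sigma<1+3\eta),\\
Y(s)&=X(s)e^{\ell(s)}/B(s)&&(1-7\eta<\sigma<1+3\eta).
\end{align*}
Then $B(s)=B(1-s)$. By \eqref{tame}, both $\big|\log|B|\big|$ and $\big|\log|Y/X|\big|$ are at most $\hh\log\tau+O(1)$. Since $A\eta=4$, it follows from \eqref{X} that
\begin{equation}\label{Y}
Y(s)\ll\varepsilon\tau^{-3}\quad(\sigma\leq1-3\eta),\qquad1/Y(s)\ll\varepsilon\tau^{-3}\quad(\sigma\geq1-\eta).
\end{equation}
Define successively
\begin{align*}
v&=Y\cdot(1+k)&&(1-7\eta<\sigma<1-3\eta),\\
\mu(s)&=1-v^+(s)+v^-(1-s)&&(\sigma>1-6\eta),\\
u&=\mu/Y&&(1-\eta<\sigma<1+3\eta),\\
\phi&=\log\big(1+u/(1-u^-)\big)&&(1-\eta<\sigma<1+2\eta),\\
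q(s)&=\frac1{2\pi i}\int_{\re w=1}\phi(w)\,Z(s+1-w)\d w&&(\sigma>1-7\eta).
\end{align*}
For large $Q$, \eqref{Y} and Lemma \ref{split} give in turn, on these domains,
$$
v\ll\varepsilon\tau^{-3},\qquad\mu=1+O(\varepsilon/\tau),\qquad u\ll\varepsilon\tau^{-3},\qquad\phi\ll\varepsilon\tau^{-3}.
$$
Also $u^-\ll\varepsilon/\tau$ for $\sigma<1+2\eta$, and $q\ll\varepsilon(\log\tau)^{1/4}$ by \eqref{tame}. All these functions are real. So for large $Q$ the map
$$
(\ell,k)\longmapsto(\ell_0+q,\,-u^-)
$$
sends $\mathcal K$ into itself. It is continuous: along a convergent sequence in $\mathcal K$, each of the integrals converges pointwise by dominated convergence, and hence locally uniformly by Vitali's theorem. The Schauder--Tychonoff theorem provides a fixed point. From now on,
\begin{equation}\label{fix}
\ell=\ell_0+q,\qquad k=-u^- .
\end{equation}

\subsection{The functional equation and the Euler product}\label{euler} The formula $v^-=Y\cdot(1+k)-v^+$ continues $v^-$ holomorphically to $\sigma<1+2\eta$. In the strip $-2\eta<\sigma<1+2\eta$ we may therefore define
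$$
\Phi(s)=1+v^-(s)+v^-(1-s),\qquad F_0(s)=\frac{B(s)\Phi(s)}{X(s)},\qquad F(s)=\frac{s+2}{s-1}F_0(s).
$$
By \eqref{sym} and the symmetry of $B$ and $\Phi$,
\begin{equation}\label{FE}
\gamma(s)F(s)=\gamma(1-s)F(1-s).
\end{equation}
Moreover,
\begin{equation}\label{Phi}
\Phi=1+O(\varepsilon/\tau)\quad(4\eta\leq\sigma\leq1-4\eta),\qquad\Phi=Y\cdot(1+k)+\mu\quad(\sigma>1-6\eta).
\end{equation}
In particular $F_0$ is holomorphic with polynomial growth in the strip. For $1-\eta<\sigma<1+2\eta$, \eqref{fix} and \eqref{Phi} give
\begin{equation}\label{right}
F_0=e^{\ell}(1+k+u)=e^{\ell}(1+u^+),
\end{equation}
and the last expression continues $F_0$ to all of $\sigma>1-\eta$.

For $1<\sigma<1+\eta$, the definition of $\phi$ can be written as
$$
\log(1+u^+)-\phi^+=\log(1-u^-)+\phi^- .
$$
The left side is holomorphic and $O(1/\tau)$ in $\sigma>1$. The right side has the same properties in $\sigma<1+\eta$. By Liouville's theorem both sides vanish. Hence $F=\zeta\exp(q+\phi^+)$ for $\sigma>1$. Adding the integrals that define $q$ and $\phi^+$, we find there that
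$$
q(s)+\phi^+(s)=\frac1{2\pi i}\int_{\re w=1}\phi(w)\Big(-\frac{\zeta'}{\zeta}\Big)(s+1-w)\d w=\sum_{m\geq2}\frac{\Lambda(m)e_m}{m^s},
$$
where
$$
e_m=\frac1{2\pi i}\int_{\re w=1}\phi(w)m^{w-1}\d w .
$$
The numbers $e_m$ are real. Moving the line towards $\re w=1-\eta$ shows that $e_m\ll\varepsilon m^{-\eta}$. We now fix $Q$ so large that also $|e_m|\log m\leq m^{-\eta/2}$ for all $m\geq2$. Then $b(m)=\Lambda(m)(1/\log m+e_m)$ satisfies \eqref{close} and (iv).

Since $0\leq b(m)\leq2\Lambda(m)/\log m$, the coefficients of $F$ are bounded by the divisor function, which gives (i). Equation \eqref{FE} continues $F$ holomorphically to $\sigma<0$, and Stirling's formula shows that $(s-1)F(s)$ has finite order. This gives (ii) and (iii), so $F\in\mathcal S$. By \eqref{right} we have $F_0(1)\neq0$, so $s=1$ is a simple pole.

\subsection{The argument} Let $t$ be large. On the segment $1-4\eta\leq\sigma\leq1$ put $W=Y\cdot(1+k)/\mu$. By \eqref{Phi},
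\begin{equation}\label{two}
F_0=e^{\ell}(1+k)\Big(1+\frac1W\Big)=\frac{B}{X}\,\mu\,(1+W).
\end{equation}
Cauchy's estimate gives $\ell'\ll(\log\tau)^{1/4}$ for $\sigma\geq1-6\eta$, and $k',\mu'\ll1/t$ on the segment. With \eqref{X} and the bound for $P'$, we obtain
\begin{equation}\label{mono}
\frac{\partial}{\partial\sigma}\log|W|\geq(A-1)\log t .
\end{equation}
By \eqref{Y} and \eqref{mono}, there is exactly one point $s_t=\sigma_t+it$ of the segment at which $|W|=1$, and $|\sigma_t-\sigma_0|<\eta$. Since $\log|W(\sigma_0+it)|\ll(\log t)^\alpha+(\log t)^{1/4}$, we also have
\begin{equation}\label{wall}
\sigma_t-\sigma_0\ll(\log t)^{\alpha-1}+(\log t)^{-3/4}.
\end{equation}
By \eqref{Phi}, \eqref{right} and \eqref{two}, the point $s_t$ is the only possible zero of $F$ at height $t$ in $\re s\geq\hh$.

Now let $\hh\leq\sigma\leq\frac34$, and suppose that $t$ is not an ordinate. We follow $\arg F$ from $+\infty+it$ to $\sigma+it$. To the right of $s_t$ we use \eqref{right} and the first form in \eqref{two}, in which $\re(1+1/W)\geq0$. This gives
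$$
\arg F(s_t)=\im\ell(s_t)+O(1).
$$
To the left of $s_t$ we use $F_0=B\Phi/X$. The argument of $\Phi$ changes by $O(1)$, because $\re(1+W)\geq0$ down to the abscissa $1-4\eta$, and $\Phi=1+o(1)$ from there on. The argument of $X$ changes by $O(1/t)$, by \eqref{X}. Therefore
$$
\pi S(\sigma,t)=\im\big\{\ell(s_t)+\log B(\sigma+it)-\log B(s_t)\big\}+O(1),
$$
where $\log B$ is the exponent in the definition of $B$. The function $\ell=\ell_0+q$ is bounded in $\re s\geq\frac65$, because $\ell_0$ and $Z$ are. This covers three of the four values of $\ell$ that come from $B$. Since $1+h=2\sigma_0$, we are left with
$$
\pi S(\sigma,t)=\im\big\{P(\sigma+it)-P(s_t)\big\}+\im\big\{\ell(s_t)+\ell(2\sigma_0-s_t)\big\}+O(1).
$$
Here the contribution of the primes cancels. Indeed $\ell$ is real, so
$$
\im\big\{\ell(s_t)+\ell(2\sigma_0-s_t)\big\}=\im\big\{\ell(\sigma_t+it)-\ell(2\sigma_0-\sigma_t+it)\big\}\ll|\sigma_t-\sigma_0|(\log t)^{1/4}.
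$$
Using \eqref{wall} and the definition of $P$, we conclude that
$$
\pi S(\sigma,t)=-\tfrac15\big(\sinh(\sigma_t-\hh)-\sinh(\sigma-\hh)\big)(2\log t)^\alpha\sin t+O\big(1+(\log t)^{\alpha-3/4}\big).
$$
The difference of hyperbolic sines lies between two positive constants. The estimate extends to ordinates by taking limits. This proves part (1).

For part (2) we use \eqref{Lit}. The range $x\geq1$ contributes $O(1)$, since $|\log F(x+it)|\leq2\log\zeta(x)$ for $x>1$. By \eqref{mono}, the factor $1+1/W$ to the right of $s_t$ and the factor $1+W$ to its left are both $\gg|x-\sigma_t|$ in modulus. They are also at most $2$, so their logarithms contribute $O(1)$. Hence, by \eqref{X}, \eqref{Phi} and \eqref{two},
$$
\pi S_1(\sigma,t)\geq\log t\int_\sigma^{\sigma_t}\big(A(\sigma_0-x)-\hh\big)\d x+O\big((\log t)^{1/4}\big).
$$
The integral is at least $\frac A2\big((\sigma_0-\frac34)^2-\eta^2\big)-\frac14>40$. This proves part (2). \qed

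\end{document}
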